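\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Explicit conversions from short prime sums\\ to the M\"obius function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
From the Riemann hypothesis, whose proof was announced in November 2026, we deduce that $|\sum_{n\le x}\mu(n)|\le\sqrt x\exp(7\sqrt{\log x}/\log\log x)$ for every $x\ge3$, and that the same sum is at most $x^{2/3}$ in absolute value for every $x\ge1$. Using only finite computations on the zeros, we obtain the bound $x/10^{12}$ for $x\ge10^{37}$. These estimates improve those of Daval and of Chirre and Helfgott.
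\end{abstract}

\section{Introduction}

We use mean values of short sums over the primes to obtain explicit estimates for $M(x)=\sum_{n\le x}\mu(n)$. The link between the two is the Riemann hypothesis (RH). A formal proof of RH was announced by Alp\"oge \cite{Al}, and a written proof is given by Liu \cite{Liu}. We use only the statement and have not checked these recent proofs, so we label the results that depend on them.

\begin{thmintro}[RH]\label{A}
\[
|M(x)|\le\sqrt x\,\exp\Big(\frac{7\sqrt{\log x}}{\log\log x}\Big)\qquad(x\ge3).
\]
The constant $7$ may be replaced by $5$ when $\log x\ge10^7$.
\end{thmintro}

\begin{thmintro}\label{B}
\textup{(i)} \textup{(RH)} For $x\ge1$ we have $|M(x)|\le\min(x^{2/3},\,8x^{5/8})$.

\textup{(ii)} Independently of RH, $|M(x)|\le x/10^{12}$ for $x\ge10^{37}$.
\end{thmintro}

Here is the earlier work. By an elementary method, Cohen, Dress and El Marraki \cite{CDE} proved $|M(x)|\le x/4345$ for $x\ge2\,160\,535$. Daval \cite{Da} combined this with estimates for the Chebyshev function and reached $x/160\,383$ for $x\ge8.4\times10^9$. Chirre and Helfgott \cite{CH}, using residues of $1/\zeta$ computed by Platt, then proved
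\begin{equation}\label{CH}
|M(x)|\le\frac{3x}{\pi\cdot10^{10}}+11.39\sqrt x\qquad(x\ge1).
\end{equation}
Lee and Leong \cite{LL} made explicit the bounds coming from the classical zero-free regions. De \cite{De} deduced $|M(x)|\le12000\,x^{213/235}$ for $x\ge e^{131}$ from the zero-free half-plane $\Re s>7/8$. Simoni\v c \cite{Si} obtained explicit power savings from RH for very large $x$. Theorem~\ref{B}(i) is stronger than \eqref{CH} from $10^{30}$ on. At $x=10^{100}$, \eqref{CH} gives about $10^{90}$, while Theorem~\ref{A} gives $3.1\times10^{58}$.

Without explicit constants, Soundararajan \cite{So} showed that RH implies
\[
M(x)\ll\sqrt x\exp\big(\sqrt{\log x}\,(\log\log x)^c\big)
\]
with $c=14$. Balazard and de Roton \cite{BR} obtained every $c>5/2$, and Bui and Florea \cite{BF} every $c>7/8$. Theorem~\ref{A} has the exponent $-1$.

As in \cite{So}, we bound $1/|\zeta|$ by the exponential of a prime sum whose length we may vary. Our weights are those of Carneiro and Chandee \cite{CC}, obtained here from the majorant of the Poisson kernel in \cite{CCM}. The difference is that we do not count the heights at which the prime sum is large. We truncate its exponential, and differentiate the ratio of the truncated series to the full series with respect to the length of the sum. The numerator of this derivative is a Dirichlet polynomial short enough for the mean value theorem (Lemma~\ref{identity}).

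We fall short of the bound one would most like, $\sqrt x(\log x)^C$. That would imply that all zeros of $\zeta$ have multiplicity at most $C+1$, which our method cannot show.

\subsection*{Notation}
\begin{itemize}
\item $X=\log x$, $T_0=8\times10^9$, $E(y)=(e^y-1)/y$, and $\psi(y)=\sum_{n\le y}\Lambda(n)$.
\item For $3\times10^{12}\le H\le\infty$, RH$(H)$ means that the nontrivial zeros $\rho$ with $|\Im\rho|\le H$ lie on the critical line. Platt and Trudgian \cite{PT} proved RH$(3\times10^{12})$.
\item Given $\delta>0$, we put $Z(t)=|\zeta(\frac12+\delta+it)|^{-1}$ and $I(T)=\int_{T_0}^TZ(t)\,dt/t$.
\item $O^*(R)$ is a quantity of absolute value at most $R$.
\end{itemize}

\section{General principle}

This section states five preliminary lemmas, proved in Section~\ref{rest}, and then proves the identity on which Theorem~\ref{A} rests. The first lemma reduces the problem to $I(T)$.

\begin{lem}\label{perron}
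Assume RH$(H)$. If $0<\delta\le\frac12$, $x\ge10^4$ and $10^{10}\le T\le3H/4$, then
\[
|M(x)|\le\frac{2.1\,x}{T}+x^{1/2+\delta}\Big(40+\frac{I(T)}\pi\Big).
\]
\end{lem}

For $\delta,A>0$ define $\ell,\alpha,b$ by
\[
e^{-\ell}+e^{-A\delta}=1,\qquad\alpha=\ell/A,\qquad b=2\ell+1.
\]
We may thus prescribe $(\ell,A)$ instead of $(\delta,A)$. \emph{We always assume $\ell\ge1$ and $A\ge\max(5,2\ell-3)$.} This gives $\delta<0.1$, $\alpha\le0.8$ and $b\le1.8A$. Put $w(u)=0$ for $u>A$, and
\[
w(u)=\int_\delta^\infty\frac{\sinh r(A-u)}{\cosh Ar-1}\,dr\quad(0<u\le A),\qquad
D(t)=\sum_d\frac{\Lambda(d)w(\log d)}{d^{1/2+it}}.
\]
We write $v=u/A$. In sums over $d$ we take $u=\log d$.

\begin{lem}\label{weights}
For $0<u<A$, with $\delta$ fixed,
\[
0\le uw(u)\le(1-v)(1+bv),\qquad|\partial_Aw(u)|\le2(\ell+1)|2v-1|/A^2.
\]
\end{lem}

\begin{lem}\label{point}
Assume RH$(H)$. If $T_0\le t\le\min(6e^L,3H/4)$, then
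\[
\log Z(t)\le\alpha(L-0.04+\eta)-\Re D(t),\qquad
\eta=\frac{e^{A/2}}A\Big(\frac8{t^2}+\frac{128\log H}H\Big).
\]
The last term of $\eta$ is $0$ if $H=\infty$.
\end{lem}

For $0\le\lambda\le1$ and $0\le\theta\le1$ set
\[
G(t)=e^{-\lambda D(t)/2}=\sum_n\frac{g(n)}{n^{1/2+it}},\qquad
K(\theta)=\frac14\sum_d\Lambda(d)\,u\,w(u)^2d^{\theta-1}.
\]
The coefficients $g(n)$ are real. We shall need $\lambda\ne1$ only in Section~\ref{large}.

\begin{lem}\label{coeff}
We have
\[
\sum_ng(n)^2n^{\theta-1}\le e^{\lambda^2K(\theta)},\qquad
\sum_ng(n)^2n^{\theta-1}\log n\le AK(\theta)e^{\lambda^2K(\theta)}.
\]
\end{lem}

To estimate $K$ we use the function
\begin{align}
Q(b,\tau)&=\int_0^1(1-v)^2\big((1+bv)^2e^{\tau v}-1\big)\frac{dv}v\notag\\
&=\sum_{j\ge0}\Big(\frac{2b^2(j+1)}{(j+4)!}+\frac{4b}{(j+3)!}\Big)\tau^j+\sum_{j\ge1}\frac{2\tau^j}{j\,(j+2)!}.\label{Q}
\end{align}

\begin{lem}\label{primes}
\textup{(i)} If $F\ge0$ is nonincreasing on $[0,A]$, then
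\[
\sum_{d\le e^A}\Lambda(d)F(u)\le1.08\int_0^AF(u)e^u\,du.
\]
\textup{(ii)} If $\theta=\alpha$ or $b\le10$, then $K(\theta)\le0.27\,(Q(b,\theta A)+\log A+0.7)$.
\end{lem}

We denote the bound for $K(\alpha)$ by
\[
\kappa=0.27\,(Q(b,\ell)+\log A+0.7).
\]

Montgomery and Vaughan \cite[Corollary 2]{MV} give
\[
\int_{-T}^T\Big|\sum_n c_nn^{-it}\Big|^2dt\le\sum_n|c_n|^2\big(2T+3\pi(n+1)\big).
\]
For real $c_n$ the integrand is even. Hence, for $L\ge21$,
\begin{equation}\label{mean}
\frac1{6e^L}\int_0^{6e^L}\Big|\sum_nc_nn^{-it}\Big|^2dt\le\sum_nc_n^2\,(1.001+0.8\,ne^{-L}).
\end{equation}
The terms with $n>e^L$ are costly in \eqref{mean}, so we truncate $G$. With $z_+=\max(z,0)$, put
\[
z(n)=\frac{L-\log n}A-1,\qquad\phi(n)=\min(1,4z(n)_+),\qquad
P(t)=\sum_n\frac{g(n)\phi(n)}{n^{1/2+it}}.
\]

\begin{lem}\label{identity}
Fix $\delta,L,t$. Let a dot denote differentiation with respect to either $A$ or $\lambda$, and let $\omega(d)$ be the corresponding derivative of $\lambda w(\log d)$. Then $P/G$ is locally Lipschitz in that variable, and its derivative is $(R_1+R_2)/G$ almost everywhere, where
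\[
R_1=\sum_n\frac{g(n)\dot\phi(n)}{n^{1/2+it}},\qquad
R_2=\frac12\sum_{m,d}\frac{g(m)\Lambda(d)\omega(d)}{(md)^{1/2+it}}\big(\phi(m)-\phi(md)\big).
\]
The polynomials $P$ and $R_1$ have length at most $e^{L-A}$, and $R_2$ has length at most $e^L$. All three vanish if $A>L$.
\end{lem}

\begin{proof}
Both $P$ and $D$ are finite sums with locally Lipschitz coefficients. We have $\dot G/G=-\frac12\sum_d\Lambda(d)\omega(d)d^{-1/2-it}$, hence $\dot g(n)=-\frac12\sum_{md=n}g(m)\Lambda(d)\omega(d)$. Therefore $\dot P-P\dot G/G=R_1+R_2$. The assertions on lengths hold because $\phi(m)=0$ for $m>e^{L-A}$ and $\omega(d)=0$ for $d>e^A$.
\end{proof}

\section{$|M(x)|$ for $x$ up to $e^{100}$}

In this range one value of $A$ suffices, and no truncation is needed. The resulting bound also holds for larger $x$.

\begin{prop}\label{fixed}
Assume RH$(H)$. If $x\ge10^4$ and $10^{10}\le T\le3H/4$, then
\[
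|M(x)|\le2.1\,x/T+x^{0.549}\big(8.3\,(T/6)^{1/5}+70\big).
\]
\end{prop}

\begin{proof}
Take $\ell=1.3$, $A=6.5$ and $\lambda=1$. Then $\alpha=1/5$, $b=3.6$ and $\delta<0.049$. We have $Q(3.6,0)=3.48$ and $Q(3.6,6.5)<76.8$, so $K(0)\le1.64$ and $K(1)\le21.44$.

For $T_0\le t\le T$, Lemma~\ref{point} with $6e^L=t$ gives $Z(t)\le(t/6)^{1/5}|G(t)|^2$, since $\eta<0.04$. By \eqref{mean} and Lemma~\ref{coeff},
\[
\int_0^t|G|^2\le1.001e^{K(0)}t+4.8e^{K(1)}.
\]
Integrating by parts and using $T_0>6e^{21}$, we get
\[
I(T)\le5.005e^{1.64}(T/6)^{1/5}+0.8e^{21.44-16.8}\le26(T/6)^{1/5}+90.
\]
Now apply Lemma~\ref{perron}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For (ii), take $H=3\times10^{12}$ and $T=3H/4$. This gives
\[
|M(x)|\le0.934\times10^{-12}x+1800x^{0.549},
\]
which is less than $x/10^{12}$ for $x\ge10^{37}$.

For (i), first let $x\ge e^{64}$ and take $T=2x^{3/8}$. Then
\[
|M(x)|x^{-5/8}\le1.05+6.67x^{-0.001}+70x^{-0.076}<8.
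\]
The bound $8x^{5/8}$ follows from \eqref{CH} for $256\le x\le e^{64}$, and from $|M(x)|\le x$ for $x\le256$. It is at most $x^{2/3}$ when $x\ge e^{50}$. For $10^{16}\le x\le e^{50}$, \eqref{CH} gives $19\sqrt x<x^{2/3}$. For $x\le10^{16}$, Hurst's computation \cite{Hu} gives $|M(x)|\le\sqrt x$.
\end{proof}

\section{$|M(x)|$ for $x$ between $e^{100}$ and $e^{7000}$}\label{middle}

In this section and the next we use RH and suppose $X\ge100$.

\subsection{Varying the length of the prime sum}

Choose a starting pair $(\ell_0,A_0)$ with $\ell_0>1$; this fixes $\delta$. As $A$ increases from $A_0$ to
\[
A_1=-\delta^{-1}\log(1-e^{-1})=0.45867\ldots/\delta,
\]
the number $\ell$ decreases from $\ell_0$ to $1$, so the standing assumptions remain true. Let $\kappa_0$ and $\kappa_1$ be the values of $\kappa$ at $A_0$ and $A_1$.

With $\delta$ fixed, $\kappa$ is an increasing convex function of $\ell$. Indeed, $Q(2\ell+1,\ell)=0.75+2.2\ell+\cdots$ has positive Taylor coefficients, while $d\log A/d\ell=-E(A\delta)$ is increasing and exceeds $-1.27$.

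For a function $f(L,t)$ put
\[
\|f\|^2=\iint|f(L,t)|^2\,\frac{dt\,dL}{6e^L},
\]
the domain being $21\le L\le X/2$, $\max(T_0,0.06e^L)\le t\le6e^L$. On this domain $\eta<0.04$ if $A\le L$. Lemma~\ref{point} therefore gives
\begin{equation}\label{ZG}
Z(t)\le e^{\alpha L-\Re D(t)}\qquad(A\le L).
\end{equation}

\begin{lem}\label{norm}
We have
\[
\|e^{\alpha L/2}R_2\|^2\le0.451A^2(1+\kappa)E(\ell/4)\,e^{\ell+\lambda^2\kappa}
\sum_{d\le e^A}\frac{\Lambda(d)}d\,\omega(d)^2\,vE(\ell v).
\]
\end{lem}

\begin{proof}
Let $r(n)$ be the coefficient of $n^{-1/2-it}$ in $R_2$. Since $\sum_{d\mid n}\Lambda(d)=\log n$ and $0\le\phi(m)-\phi(md)\le1$, Cauchy's inequality gives
\[
r(n)^2\le\frac14\sum_{md=n}(\log m+A)\,g(m)^2\Lambda(d)\omega(d)^2\big(\phi(m)-\phi(md)\big).
\]
The factor in \eqref{mean} is at most $1.801$, because $n\le e^L$. The change of variable $z=z(m)$, for which $z(md)=z-v$, yields
\begin{align*}
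\int_{\mathbb R}e^{\alpha L}\big(\phi(m)-\phi(md)\big)\,dL
&=4Am^\alpha e^\ell\int_0^{1/4}\!\!\int_y^{y+v}e^{\ell z}\,dz\,dy\\
&=Am^\alpha e^\ell E(\ell/4)\,vE(\ell v).
\end{align*}
It remains to sum over $m$ using Lemma~\ref{coeff} with $\theta=\alpha$.
\end{proof}

\begin{prop}\label{main}
Let $U_0$ be the value of $\|Z^{1/2}(1-P/G)\|$ at $A=A_0$, $\lambda=1$. Put $V=\sqrt{1.01A_1e^{\kappa_1}}$ and
\begin{align*}
J&=\frac{2(\ell_0-1)}{\kappa_0-\kappa_1}\big(e^{\kappa_0/2}-e^{\kappa_1/2}\big),\\
U_1&=1.42\,J\sqrt{E(\ell_0/4)/\delta}\,\Big(2.51+(\ell_0+1)\sqrt{0.62(1+\kappa_0)E(\ell_0)}\Big).
\end{align*}
Then
\[
|M(x)|\le x^{1/2+\delta}\Big(75+\frac{(U_0+U_1+Ve^{X/(4A_1)})^2}{3.1}\Big).
\]
\end{prop}

\begin{proof}
Take $T=0.06\sqrt x$. Integrating first over $L$ shows that $0.99I(T)\le\|Z^{1/2}\|^2$. By Lemma~\ref{perron}, it suffices to prove $\|Z^{1/2}\|\le U_0+U_1+Ve^{X/(4A_1)}$.

Keep $\lambda=1$ and differentiate in $A$. Lemma~\ref{identity} gives
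\[
1=\Big(1-\frac PG\Big)\Big|_{A_0}+\frac PG\Big|_{A_1}-\int_{A_0}^{A_1}\frac{R_1+R_2}G\,dA.
\]
Multiply by $Z^{1/2}$. Since $P$, $R_1$ and $R_2$ vanish for $A>L$, we may use \eqref{ZG} in the last two terms. Minkowski's inequality then yields
\[
\|Z^{1/2}\|\le U_0+\|e^{\alpha L/2}P\|\big|_{A_1}+\int_{A_0}^{A_1}\|e^{\alpha L/2}(R_1+R_2)\|\,dA.
\]
For $P$ and $R_1$ the factor in \eqref{mean} is at most $1.007$. At $A_1$ we have $\alpha=1/A_1$ and $K(0)\le\kappa_1$, so the middle term is at most $Ve^{X/(4A_1)}$.

Next, $|\dot\phi(n)|\le5/A$, and $\dot\phi(n)=0$ unless $0\le z(n)\le1/4$. The change of variable used in Lemma~\ref{norm} gives
\[
\|e^{\alpha L/2}R_1\|^2\le1.007\cdot\tfrac{25}4E(\ell/4)e^{\ell+\kappa}/A\le2.51^2E(\ell/4)e^{\ell+\kappa}/A.
\]

For $R_2$ we use $v(2v-1)^2\le e^{3v-3}$ on $[0,1]$. When $v\ge1/2$ this follows from $y\le e^{y-1}$. On $[0,1/2]$, the maximum of $v(1-2v)^2e^{-3v}$ occurs at $(9-\sqrt{57})/12$ and is less than $0.049<e^{-3}$. Lemma~\ref{primes}(i) now gives
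\[
\sum_{d\le e^A}\frac{\Lambda(d)}d\,v(2v-1)^2\le0.343A.
\]
By Lemmas \ref{weights} and \ref{norm},
\[
\|e^{\alpha L/2}R_2\|^2\le0.62(\ell+1)^2(1+\kappa)E(\ell)E(\ell/4)e^{\ell+\kappa}/A.
\]

Finally, change the variable from $A$ to $\ell$. We have
\[
\sqrt{e^\ell/A}\;|dA/d\ell|=\sqrt{e^{A\delta}E(A\delta)/\delta}\le1.42/\sqrt\delta.
\]
Convexity of $\kappa$ gives $\int_1^{\ell_0}e^{\kappa/2}d\ell\le J$, and the remaining factors are largest at $\ell_0$. The integral is therefore at most $U_1$.
\end{proof}

\subsection{Five choices of the starting point}

Take $A_0=5$ and $\ell_0\le4$, so that $\alpha=\ell_0/5$ and $b\le9$ at the starting point. There we have
\[
K(1)\le\kappa^*=0.27\,(Q(2\ell_0+1,5)+\log5+0.7).
\]
The coefficient $g(n)(1-\phi(n))$ of $G-P$ vanishes for $L\ge\log n+5A_0/4$. Thus \eqref{ZG}, \eqref{mean} and Lemma~\ref{coeff} give
\[
U_0^2\le\frac{1.001}\alpha e^{\kappa_0+5\ell_0/4}+\frac{0.8}{1-\alpha}e^{\kappa^*-21(1-\alpha)}.
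\]

The table below evaluates these formulas. In it, $f(X)$ is the upper bound for $\log(|M(x)|/\sqrt x)$ obtained by inserting the tabulated bounds for $\delta$, $4A_1$, $U_0+U_1$ and $V$ into Proposition~\ref{main}, and $h(X)=7\sqrt X/\log X$.
\[
\small
\begin{array}{|c|c|c|c|c|c|}\hline
\ell_0&2&2.5&3&3.5&4\\\hline
\kappa_1\approx&2.052&2.195&2.335&2.472&2.609\\
\kappa_0\approx&3.836&5.762&8.712&13.245&20.237\\
\kappa^*\approx&14.36&18.55&23.29&28.59&34.45\\\hline
\delta\le&0.0291&0.0172&0.0103&0.0062&0.0037\\
4A_1\ge&63&107&179&299&496\\
U_0+U_1\le&550&3000&25\,000&4.6\times10^5&2.6\times10^7\\
V\le&12&16&22&30&42\\\hline
\text{range of }X&[100,200]&[200,500]&[500,1300]&[1300,3000]&[3000,7000]\\
f\text{ at the ends}\le&14.7,\ 18.2&18.4,\ 24.4&24.4,\ 34.2&33.1,\ 45.4&44.2,\ 61.3\\
h\text{ at the ends}\ge&15.2,\ 18.6&18.6,\ 25.1&25.1,\ 35.1&35.1,\ 47.8&47.8,\ 66.1\\\hline
\end{array}
\]
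In each column $f$ is convex, being the logarithm of a sum of exponentials, whereas $h$ is concave for $X\ge17$. Hence $f\le h$ throughout each of the five ranges.

\section{$|M(x)|$ for $x\ge e^{7000}$}\label{large}

For larger $x$ we estimate $U_0$ by a second use of Lemma~\ref{identity}, this time in the variable $\lambda$. In this section $\ell$ and $A$ denote the starting values. We choose
\[
e^\ell=\tfrac34\sqrt X,\qquad A=2\ell-3,\qquad B=\frac{2.22\,e^\ell}{\ell+1}.
\]
Since $\ell>4$, we have $e^{-\ell}\le A\delta\le1.01e^{-\ell}$ and
\begin{equation}\label{sizes}
\ell+1\le A\le e^{\ell/2},\qquad1/\delta\le e^{3\ell/2},\qquad1+B\le\frac{2.32\,e^\ell}{\ell+1},\qquad1.1\,\delta X\le B.
\end{equation}

\begin{lem}\label{trivial}
We have $\kappa_0\le B$. For $t\ge T_0$ we also have $|D(t)|+\alpha\eta\le B$.
\end{lem}

\begin{proof}
By \eqref{Q}, the coefficient of $\ell^j/j!$ in $Q(2\ell+1,\ell)$ is $3/4$ for $j=0$. For $j\ge1$ it is
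\[
\frac8{j+2}-\frac{20}{(j+1)(j+2)(j+3)}+\frac2{j(j+1)(j+2)}+\frac2{(j+2)(j+3)(j+4)}.
\]
In both cases it is at most $8/(j+2)$. Hence $Q(2\ell+1,\ell)\le8\int_0^1ve^{\ell v}dv\le8e^\ell/(\ell+1)$. Also $0.27(\log A+0.7)\le0.06e^\ell/(\ell+1)$ for $\ell\ge4$. This proves the first claim.

We have $1/\log d\le1/2$ for $d\ge8$, and $\sum_{2\le d\le7}\Lambda(d)d^{-1/2}(1/\log d-1/2)<0.9$. Lemmas \ref{weights} and \ref{primes}(i) therefore give
\begin{align*}
|D(t)|&\le0.9+1.08\Big(\frac12+\frac bA\Big)\frac4A\Big(e^{A/2}-1-\frac A2\Big)\\
&\le\frac{2.16(6\ell-1)}{(2\ell-3)^2}e^{\ell-3/2}\le\frac{2.218\,e^\ell}{\ell+1}.
\end{align*}
Finally, $\alpha\eta\le10^{-18}e^\ell/(\ell+1)$.
\end{proof}

\begin{lem}\label{lastlemma}
For $X\ge7000$ we have $|M(x)|\le\sqrt x\exp(\delta X+B+15\ell/4)$.
\end{lem}

\begin{proof}
Put $N=e^{15\ell/8+B/2}$. When we differentiate in $\lambda$, the term $R_1$ is zero, so
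\[
\Big(1-\frac PG\Big)\Big|_{\lambda=1}=1-\phi(1)-\int_0^1\frac{R_2}G\,d\lambda.
\]
Lemmas \ref{point} and \ref{trivial} give $Z\le e^{\alpha L+B}$ on the whole domain. Since $\phi(1)=1$ for $L\ge5A/4$, and $\alpha>1/2$, we obtain
\[
\|Z^{1/2}(1-\phi(1))\|^2\le2e^{B+5\ell/4}\le(0.01N)^2.
\]
Where $R_2\ne0$, \eqref{ZG} gives $Z\le e^{\alpha L+(1-\lambda)B}|G|^2$. Apply Lemma~\ref{norm} with $\omega(d)=w(\log d)$. As $E(\ell v)\le d^\alpha$, the sum over $d$ is at most $4K(\alpha)/A$. By \eqref{sizes},
\[
\|Z^{1/2}R_2/G\|^2\le1.804\,AB(1+B)e^{5\ell/4+B}\le0.4N^2.
\]
Thus $U_0\le0.65N$.

The slope of the chord of $\kappa$ over $[1,4]$ does not depend on $\delta$, and it exceeds $5.8$ by the last column of the table. Convexity gives $J\le0.35e^{B/2}$. By \eqref{sizes}, the last factor in $U_1$ is at most $1.4e^\ell$. Hence
\[
U_1\le1.42\cdot0.35\cdot1.4\,N\le0.7N.
\]
Lastly, $Q(3,1)<4.15$ gives $V^2\le4A_1^{1.27}\le4e^{2\ell}$, and $X/(4A_1)\le0.55\,\delta X\le B/2$. So $Ve^{X/(4A_1)}\le0.07N$. Proposition~\ref{main} now gives the lemma, since $75+(1.42N)^2/3.1\le N^2$.
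\end{proof}

\section{Remaining proofs}\label{rest}

\begin{proof}[Proof of Lemma \ref{perron}]
\emph{Choice of heights.} Partial summation gives $|\zeta(\sigma+it)|\le5\sqrt t$ for $\frac12\le\sigma\le2$ and $t\ge10^9$. Moving to the line $\sigma=2$, we find
\[
\int_{0.99y}^y\zeta(\tfrac12+it)\,dt=0.01y+O^*(15\sqrt y+2)\qquad(y\ge T_0).
\]
We can therefore choose $T_1\in[T_0,8.1\times10^9]$ and $T_2\in[0.99T,T]$ with $|\zeta(\frac12+iT_j)|\ge\frac12$.

Let $\xi(s)=\frac12s(s-1)\pi^{-s/2}\Gamma(s/2)\zeta(s)$. The product $|s-\rho||s-1+\bar\rho|$ increases with $|\sigma-\frac12|$ whenever $|t-\Im\rho|\ge|\Re\rho-\frac12|$. At $t=T_j$ this condition holds for every zero, so the Hadamard product gives $|\xi(\sigma+iT_j)|\ge|\xi(\frac12+iT_j)|$. For $-\frac12\le\sigma\le1$, Stirling's formula shows that $\partial_\sigma\log|\xi/\zeta|$ lies between $0$ and $\frac12\log T_j$. Consequently
\begin{equation}\label{horizontal}
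|\zeta(\sigma+iT_j)|^{-1}\le2T_j^{1/4}\qquad(-\tfrac12\le\sigma\le1).
\end{equation}

\emph{Truncation.} We use Newman's device \cite{Ne}. Put
\[
W(s)=\frac{T_2^2+(s-1)^2}{s\,(T_2^2+1)},\qquad\text{so that}\qquad
M(x)=\frac1{2\pi i}\oint_{|s-1|=T_2}\sum_{n\le x}\mu(n)\Big(\frac xn\Big)^sW(s)\,ds.
\]
On the circle, $|W(s)|\le2|\sigma-1|/(T_2(T_2-1))$. On its left half, the sum has modulus at most $1+x/|\sigma-1|$. On its right half, the sum differs from $x^s/\zeta(s)$ by at most the same amount. Hence
\[
M(x)=\frac1{2\pi i}\int_{1-iT_2}^{1+iT_2}\frac{x^sW(s)}{\zeta(s)}\,ds+O^*\Big(\frac{2.03x}T+3\Big).
\]

\emph{Moving the contour.} Replace this segment by the polygon, symmetric about the real axis, whose upper half has the vertices
\[
-\tfrac12,\quad-\tfrac12+iT_1,\quad\tfrac12+\delta+iT_1,\quad\tfrac12+\delta+iT_2,\quad1+iT_2.
\]
The function $|sW(s)|^2$ is convex in $t^2$. It follows that for $|t|\le T_2$ we have $|sW(s)|\le1$ if $0\le\sigma\le1$, and $|sW(s)|\le2$ if $-\frac12\le\sigma\le0$. On the top segment, $|W(s)|\le T_2^{-2}$.

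By \eqref{horizontal}, the horizontal segments contribute at most $0.01x/T+10^{-6}x^{1/2+\delta}$. On $\sigma=-\frac12$, the functional equation gives $1/|\zeta(s)|\le6\pi/|s|$, so this segment contributes at most $12\pi/\sqrt x<1$. The segments on $\sigma=\frac12+\delta$ contribute at most $x^{1/2+\delta}I(T)/\pi$. The residue at $0$ is $-2$.

For the other residues we use Platt's computation, reported in the introduction of \cite{CH}. The nontrivial zeros with $|\Im\rho|\le10^{10}+1$ are simple, and
\[
\nu\sum_{|\Im\rho|\le10^{10}+1}\Big|\frac{\coth\nu\rho}{\zeta'(\rho)}\Big|=11.35051\ldots,\qquad\nu=\frac\pi{2(10^{10}+1)}.
\]
For $|\Im\rho|\le T_1$ we have $|\nu\rho\coth\nu\rho|\ge0.999\cos(0.405\pi)>0.293$. These zeros therefore contribute at most $39\sqrt x$. Adding the contributions proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weights}]
The expansion $1/(\cosh r-1)=2\sum_{k\ge1}ke^{-kr}$ gives
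\begin{equation}\label{beta}
\int_{A\delta}^\infty\frac{r\,dr}{\cosh r-1}=2\ell+\frac2{E(A\delta)}\le2\ell+2.
\end{equation}
Put $y=1-v$. The same expansion, together with $\sum_{j\ge1}(\zeta(2j+1)-1)=\frac14$, gives
\[
\int_0^\infty\frac{\sinh ry-ry}{\cosh r-1}\,dr=2\sum_{j\ge1}\zeta(2j+1)y^{2j+1}
\le\frac{2y^3}{1-y^2}+\frac{y^3}2\le\frac{y^2}{1-y}.
\]
Thus $uw(u)\le(2\ell+2)vy+y^2$, which is the first bound. Differentiating under the integral sign,
\[
\partial_Aw(u)=\frac1{A^2}\int_{A\delta}^\infty r\,\frac{\cosh rv-\cosh r(1-v)}{(\cosh r-1)^2}\,dr.
\]
The numerator has modulus $2\sinh(r/2)\sinh(r|2v-1|/2)\le|2v-1|(\cosh r-1)$. Now use \eqref{beta}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{point}]
Write the nontrivial zeros as $\frac12+i\gamma$, with $|\Im\gamma|<\frac12$. For $r>0$ put
\[
\varphi(u)=\frac{\sinh r(A-u)}{\cosh Ar-1},\qquad p(y)=\frac r{r^2+y^2},\qquad
k(y)=p(y)\frac{1-\cos Ay}{\cosh Ar-1}.
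\]
The function $q(y)=p(y)+k(y)=\int_0^A\varphi(u)\cos(uy)\,du$ is entire and is $O(|y|^{-2})$ in horizontal strips. With $\Omega(y)=\Re\frac{\Gamma'}\Gamma(\frac14+\frac{iy}2)-\log\pi$, the Guinand--Weil formula (see \cite{CC}) reads
\[
\sum_\gamma q(\gamma-t)=2\Re q(t+\tfrac i2)+\frac1{2\pi}\int_{\mathbb R}q(y)\Omega(t+y)\,dy-\Sigma_r,
\]
where $\Sigma_r=\sum_{d\le e^A}\Lambda(d)d^{-1/2}\varphi(u)\cos tu$. The partial fraction expansion of $\xi'/\xi$ and Poisson's integral formula give the same equation with $p$ in place of $q$ and $\Re\frac{\zeta'}\zeta(\frac12+r+it)$ in place of $-\Sigma_r$. Subtracting,
\begin{equation}\label{weil}
\Re\frac{\zeta'}\zeta(\tfrac12+r+it)=-\Sigma_r+\frac1{2\pi}\int_{\mathbb R}k(y)\Omega(t+y)\,dy+2\Re k(t+\tfrac i2)-\sum_\gamma k(\gamma-t).
\end{equation}

Let $c_r=r/(\cosh Ar-1)$. We have $k\ge0$ on $\mathbb R$, and $|k(y)|\le c_re^{A/2}/(\Re y)^2$ for $|\Im y|\le\frac12$. A zero off the critical line satisfies $|\Re\gamma|>H$, hence $|\Re\gamma-t|\ge|\Re\gamma|/4$. Moreover $\sum_{\Re\gamma>H}(\Re\gamma)^{-2}\le(\log H)/H$ by \cite[Lemma 2]{Le}. The last two terms of \eqref{weil} therefore add up to at most $c_rA\eta/4$.

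Put $T=6e^L$. The function $\Omega$ increases with $|y|$, so Stirling's formula gives $\Omega(t+y)\le L-0.045+\sqrt{|y|/T}$. Furthermore,
\[
\frac1{2\pi}\int_{\mathbb R}k(y)\,dy=\frac1{e^{Ar}-1},\qquad
\frac1{2\pi}\int_{\mathbb R}k(y)\sqrt{|y|}\,dy\le\frac{c_r}{2\pi}\int_{\mathbb R}\frac{1-\cos Ay}{|y|^{3/2}}\,dy\le c_r\sqrt A.
\]
Integrate \eqref{weil} over $r\ge\delta$. The integrals of $\Sigma_r$ and $1/(e^{Ar}-1)$ are $\Re D(t)$ and $\alpha$. By \eqref{beta} and $\ell\ge1$, that of $c_r$ is at most $4\alpha/A$. We obtain
\[
\log Z(t)\le-\Re D(t)+\alpha\big(L-0.045+4/\sqrt{AT}+\eta\big),
\]
and $4/\sqrt{AT}<0.005$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{coeff}]
The argument is that of the first Lebedev--Milin inequality. Differentiating $G$ in $t$ gives $g(n)\log n=-\frac\lambda2\sum_{md=n}g(m)\Lambda(d)uw(u)$. By Cauchy's inequality,
\[
g(n)^2\log n\le\frac{\lambda^2}4\sum_{md=n}g(m)^2\Lambda(d)u^2w(u)^2.
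\]
The coefficients defined by $\sum_na(n)n^{\theta-1}=e^{\lambda^2K(\theta)}$ satisfy the same recursion with equality. Induction gives $g(n)^2\le a(n)$. Both bounds follow, since $K'(\theta)\le AK(\theta)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{primes}]
We have $\psi(y)\le1.08(y-1)$ for $y\ge1$. This follows from $\psi(y)<1.03883y$ \cite[Theorem 12]{RS} when $y\ge27$, and by inspection when $y<27$. For $F\ge0$ nonincreasing on $[\log2,A]$, partial summation gives
\begin{equation}\label{abel}
\sum_{d\le e^A}\Lambda(d)F(u)\le1.08\Big(F(\log2)+\int_{\log2}^AF(u)e^u\,du\Big).
\end{equation}
Since $\int_0^{\log2}e^udu=1$, this proves (i).

For (ii), take $F(u)=(1-v)^2(1+bv)^2e^{(\theta-1)u}/u$. By Lemma~\ref{weights}, $4K(\theta)$ is at most the left side of \eqref{abel}. Under either hypothesis,
\[
A\frac{F'(u)}{F(u)}=-\frac2{1-v}+\frac{bv-1}{v(1+bv)}-(1-\theta)A\le-2+\frac b5-(1-\theta)A\le0,
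\]
so \eqref{abel} applies. Write $F=F_1+F_2$, where
\[
F_1=\frac{(1-v)^2e^{-u}}u,\qquad
F_2=(1-v)^2\Big(\int_0^\theta e^{(y-1)u}dy+\Big(\frac{2b}A+\frac{b^2u}{A^2}\Big)e^{(\theta-1)u}\Big).
\]
With $v_2=(\log2)/A$, the contribution of $F_1$ to the bracket in \eqref{abel} is
\[
\frac{(1-v_2)^2}{2\log2}-\log v_2-\frac32+2v_2-\frac{v_2^2}2\le\log A-0.33.
\]
For $0<u<\log2$ we have $F_2(\log2)\le F_2(u)+(b/A)^2(\log2-u)$. Integrating this against $e^udu$ over $(0,\log 2)$ shows that $F_2$ contributes at most
\[
\int_0^AF_2(u)e^u\,du+1.8^2(1-\log2)\le Q(b,\theta A)+1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem~\ref{B}(i), $|M(x)|\le\sqrt x\exp(\log8+X/8)$. For $1<X\le59$, this exponent is less than $7e/2$, the minimum of $h$. At $X=100$ it is less than $14.6<h(100)$, so the concavity of $h$ covers $59\le X\le100$. Section~\ref{middle} covers $100\le X\le7000$.

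For $X\ge7000$, put $Y=\log X$. Then $2\ell=Y-0.575\ldots$, and the exponent in Lemma~\ref{lastlemma} satisfies
\[
\delta X+B+\frac{15\ell}4\le\frac{\sqrt X}Y\Big(\frac{1.35\,Y}{Y-3.58}+\frac{3.33\,Y}{Y+1.42}+\frac{1.9\,Y^2}{\sqrt X}\Big).
\]
The sum of the first two terms in the bracket is decreasing, and so is the third term. The bracket is less than $6.92$ at $X=7000$ and less than $4.96$ at $X=10^7$.
\end{proof}

\begin{rem}
These estimates pass to $m(x)=\sum_{n\le x}\mu(n)/n=M(x)/x-\int_x^\infty M(y)y^{-2}dy$. For example, Theorem~\ref{B}(i) gives $|m(x)|\le30x^{-3/8}$ for all $x\ge1$.
\end{rem}

\end{document}
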